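# Factors of sparse polynomials: polynomial bounds in positive characteristic and for small height

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sparsity conjecture says that every factor of a polynomial with $s$ terms and bounded individual degree $d$ has $\mathrm{poly}(s)$ terms. The best known bound in $n$ variables is $s^{O(d^2\log n)}$. We prove the conjecture over every field of positive characteristic $p$, with an exponent depending only on $p$ and $d$. In characteristic zero we prove the bound $s^{O(d^2)}H^{3}$ for polynomials of height $H$, which gives the conjecture for integer coefficients of polynomial size. In both settings this yields deterministic polynomial-time factoring. In fixed characteristic we also bound exact quotients and roots of arbitrary degree, and obtain a deterministic quasi-polynomial divisibility test.

## 1. Introduction

For $f\in K[x_1,\dots,x_n]$, let $\operatorname{supp}f$ be its set of exponent vectors and $\|f\|_0$ its number of terms. Let $P_f$ be its Newton polytope and $\operatorname{ideg}f=\max_i\deg_{x_i}f$ its individual degree. Logarithms without a base are natural.

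Von zur Gathen and Kaltofen [GK85] asked how many terms a factor of a sparse polynomial can have. There is no polynomial bound in general, since $\prod_i(x_i^d-1)$ has $2^n$ terms and a factor with $d^n$ terms. For bounded $d$, a polynomial bound has been conjectured [Vol17, BSV20, BV25].

**Sparsity conjecture.** *Fix a field $K$ and an integer $d$. There is a constant $C$ such that $\|g\|_0\le\|f\|_0^{C}$ whenever $g$ divides a nonzero polynomial $f$ over $K$ with $\operatorname{ideg}f\le d$.*

The strong form of the conjecture asks for $C=\mathrm{poly}(d)$, independently of $K$.

### Previous results

Write $s=\|f\|_0$.

- The conjecture holds for $d=1$ (Shpilka–Volkovich [SV10]) and $d=2$ (Volkovich [Vol17]).
- For $d\ge3$, the best general bound is $s^{O(d^2\log n)}$, due to Bhargava, Saraf and Volkovich [BSV20]. See [CS26, BKRS26] for recent accounts. To our knowledge, no polynomial bound was known over any field, even for $d=3$.
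- If $f$ or the factor has a symmetric Newton polytope, Bhargava, Hu and Shaaban [BHS26] prove the bound $s^{O(d)}$, improving work of Bisht and Saxena. They also construct factors with $s^{\Omega(d^{1/3}/\log d)}$ terms in characteristic zero.
- The quotient of $f$ by a multilinear factor has $s^{O(d\log s)}$ terms (Bisht–Volkovich [BV25]). An exact root of $f$ has $s^{O(d\deg f)}$ terms, where $\deg f$ is the total degree [ER26].
- The fastest deterministic algorithm for complete factorization takes time $\mathrm{poly}(n,s^{d^2\log n})$ (Chuyoon–Shpilka [CS26]).

### New results

**Theorem A.** *The sparsity conjecture holds over every field of characteristic $p>0$. More precisely, let $d\ge2$, and let $f\ne0$ have $s$ terms and $\operatorname{ideg}f\le d$. Then every factor $g$ of $f$ satisfies*
$$\|g\|_0\le s^{C(p,d)},\qquad C(p,d)=\big((p-1)\lceil\log_p d\rceil\big)^{d-1}.$$

For example, when $d=3$ and $p\in\{2,3\}$, every factor has at most $s^4$ terms.

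For $f$ with algebraic coefficients, let $H(f)$ be the absolute multiplicative Weil height of its coefficient vector, recalled in §3.3. If the coefficients are integers of absolute value at most $M$, then $H(f)\le M$.

**Theorem B.** *There is an absolute constant $C$ with the following property. Let $f\in\overline{\mathbb Q}[x_1,\dots,x_n]$ be nonzero, with $s$ terms and $\operatorname{ideg}f\le d$. If $f=gh$ over $\mathbb C$, then for every $0<\varepsilon\le1$,*
$$\|g\|_0\,\|h\|_0\le s^{\,C\varepsilon^{-3}d^2}\,H(f)^{2+\varepsilon}.$$

So the strong form holds for polynomials of height at most $s^{\mathrm{poly}(d)}$. In particular, every factor of a polynomial with coefficients in $\{0,\pm1\}$ has $s^{O(d^2)}$ terms.

For quotients and roots in characteristic $p$, the exponent is only logarithmic in the degree.

**Theorem C.** *Let $g,h$ be nonzero polynomials in characteristic $p$. Suppose $\operatorname{ideg}g<p^e$ with $e\ge1$, and put $\lambda=(p-1)e$. Then*

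1. $\|g\|_0\le\|gh\|_0\,\|h\|_0^{\lambda-1}$;
2. $\|g\|_0\le\|g^r\|_0^{\lambda}$ *for every $r\ge1$.*

*For every $p$ and $e$, the exponent $\lambda-1$ in (1) is best possible.*

For fixed $p$ and polynomially bounded degree, both bounds are quasi-polynomial.

**Corollary D.** *Fix a prime $p$ and an integer $d$. There are deterministic algorithms for the following tasks.*

1. *Completely factor a sparse polynomial of individual degree at most $d$ in polynomial time. This holds over finite fields of characteristic $p$, and over $\mathbb Q$ when the coefficients are integers written in unary.*
2. *Over finite fields of characteristic $p$, given $f,h$ with at most $s$ terms and individual degree at most $D\ge2$, decide whether $h\mid f$ in $\mathrm{poly}(n,(2s)^{\log D})$ operations.*
3. *Over the same fields, given such an $f$, find all its factors of individual degree at most $d$, up to monomial multiples, in a number of operations quasi-polynomial in $nsD$.*

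Part (2) was known for divisors of constant total degree [For15] and for bounded $D$ [Vol17]. Part (3) answers, in fixed characteristic, a question of Dutta, Sinhababu and Thierauf [DST24] that was left open in [BKRS26].

**What remains open.** The exponent in Theorem A depends on $p$ and is not polynomial in $d$, so we do not prove the strong form in positive characteristic. We also do not prove the conjecture for arbitrary coefficients in characteristic zero.

### Method and credit

We share the Newton polytope viewpoint with the work of Soprunov and Soprunova on toric codes [SS09]. They control factors through Ostrowski's identity $P_{gh}=P_g+P_h$. They then control the summands by reducing lattice points modulo a small integer: a polytope with no lattice segment of length $q$ has at most one lattice point in each class modulo $q$.

Newton polytopes were first applied to the sparsity problem by Dvir and Oliveira (see [BSV20]). Counting lattice points alone cannot solve it, because a lattice polytope in $[0,2]^n$ with $n$ vertices can contain $n^{\Omega(\log n)}$ lattice points [BSV20].

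In §2 we also reduce exponents modulo $q$, with $q$ a power of the characteristic. Extracting a residue class then commutes with multiplication by $g^q$. This lets us shrink the summand $P_h$ while keeping $g$ fixed and the product sparse. The extraction maps are the Cartier operators familiar from Christol's theorem [Chr79].

In §3 we use the additivity of widths under Minkowski sums. We join a point of the torus where $g$ is large to a point where $h$ is large, along a direction in which $P_f$ is thin. The direction comes from a variant of the coupling arguments of Marton [Mar86] and Talagrand [Tal96].

## 2. Positive characteristic

Extending the field does not change supports, so we assume that $K$ is algebraically closed of characteristic $p$. Fix $e\ge1$, and put $q=p^e$ and $\lambda=(p-1)e$.

Grouping exponents by their classes modulo $q$, we can write every polynomial $u$ uniquely as
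$$u=\sum_{c\in\{0,\dots,q-1\}^n}x^c\,\Lambda_c(u)^q .$$
The following properties are immediate from this decomposition.

- **(a)** $\Lambda_c(uv^q)=\Lambda_c(u)\,v$.
- **(b)** $\|\Lambda_c(u)\|_0$ is the number of points of $\operatorname{supp}u$ congruent to $c$ modulo $q$.
- **(c)** If $\Lambda_c(u)\neq0$, then $\operatorname{ideg}\Lambda_c(u)\le(\operatorname{ideg}u)/q$.

**Lemma 1.** *If $u\ne0$ and $0\le j<q$, then $\|u^j\|_0\le\|u\|_0^\lambda$.*

*Proof.* Write $j=\sum_{i<e}j_ip^i$ with $0\le j_i<p$. Then $u^j=\prod_i(u^{p^i})^{j_i}$ is a product of $\sum_i j_i\le\lambda$ polynomials, each with exactly $\|u\|_0$ terms. ∎

**Lemma 2.** *If $\operatorname{ideg}g<q$, then for all $u$ and $c$,*
$$\|\Lambda_c(ug)\|_0\le\|u\|_0\qquad\text{and}\qquad\|g\,u^q\|_0=\|g\|_0\|u\|_0 .$$

*Proof.* The points of $\operatorname{supp}g$ are pairwise incongruent modulo $q$. An exponent of $ug$ congruent to $c$ has the form $a+m$ with $a\in\operatorname{supp}u$ and $m\in\operatorname{supp}g$. Here $a$ determines $m$ modulo $q$, and hence determines $m$. With (b), this proves the first claim.

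The sums $m+qa$, for $m\in\operatorname{supp}g$ and $a\in\operatorname{supp}u$, are pairwise distinct. So no terms of $gu^q$ combine, which proves the second claim. ∎

**Lemma 3 (shrinking the cofactor).** *Let $g,h\neq0$, with $\operatorname{ideg}g<q$ and $h$ nonconstant. There is a polynomial $h_1\ne0$ such that*
$$\operatorname{ideg}h_1\le\operatorname{ideg}h-1\qquad\text{and}\qquad\|gh_1\|_0\le\|gh\|_0^{\lambda}.$$

*Proof.* Since $h^{q-1}\ne0$, we can choose $c$ with $h_1:=\Lambda_c(h^{q-1})\ne0$. By (c),
$$\operatorname{ideg}h_1\le\tfrac{q-1}{q}\operatorname{ideg}h<\operatorname{ideg}h .$$
Degrees are integers, so the first claim follows.

Put $f=gh$. Then $h^{q-1}g^q=f^{q-1}g$. Applying $\Lambda_c$ and using (a) gives
$$h_1\,g=\Lambda_c(f^{q-1}g).$$
By Lemmas 2 and 1, the right side has at most $\|f^{q-1}\|_0\le\|f\|_0^\lambda$ terms. ∎

Apply Lemma 3 repeatedly, with the same $g$. After at most $\operatorname{ideg}h$ steps the cofactor is a nonzero constant. Hence, for nonzero $g,h$ with $\operatorname{ideg}g<q$,
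$$\|g\|_0\le\|gh\|_0^{\,\lambda^{\operatorname{ideg}h}}.\tag{1}$$

**Proof of Theorem A.** Write $f=gh$. Take $e=\lceil\log_pd\rceil$, so that $q\ge d$ and $C:=C(p,d)=\lambda^{d-1}\ge1$. We use induction on $n$, the case $n=0$ being trivial.

Suppose some variable $y$ does not occur in $g$. Write $h=\sum_jh_jy^j$ and choose $h_j\ne0$. Then $gh_j$ is the coefficient of $y^j$ in $f$. By induction, $\|g\|_0\le\|gh_j\|_0^C\le s^C$.

Suppose some variable $y$ does not occur in $h$. Write $g=\sum_jg_jy^j$. The products $g_jh$ are the coefficients of $f$ with respect to $y$. By induction,
$$\|g\|_0=\sum_j\|g_j\|_0\le\sum_j\|g_jh\|_0^C\le s^C .$$

Otherwise every variable occurs in both $g$ and $h$. Both then have individual degree at most $d-1<q$, and (1) gives $\|g\|_0\le s^{\lambda^{d-1}}$. ∎

**Proof of Theorem C.** For the first bound, Lemmas 2 and 1 give
$$\|g\|_0\|h\|_0=\|gh^q\|_0=\|(gh)\,h^{q-1}\|_0\le\|gh\|_0\,\|h\|_0^\lambda .$$

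For the second, taking $p$-th powers preserves the number of terms, so we may assume $p\nmid r$. Choose $1\le j<q$ and $k\ge0$ with $rj=1+kq$. Then
$$\|g\|_0\le\|g\|_0\|g^k\|_0=\|g\,(g^k)^q\|_0=\|(g^r)^j\|_0\le\|g^r\|_0^\lambda .$$

For sharpness, take $h=x_1+\dots+x_n$ and $g=h^{q-1}=\prod_{i<e}(h^{p-1})^{p^i}$. Then $\|h\|_0=\|gh\|_0=n$. The polynomial $h^{p-1}$ contains every monomial of degree $p-1$. By uniqueness of base-$p$ expansions, $\|g\|_0=\binom{n+p-2}{p-1}^e$, which has order $n^\lambda$ as $n\to\infty$. ∎

## 3. Characteristic zero

For a complex polynomial $u$, let $\|u\|_1$ and $\|u\|_2$ be the $\ell^1$ and $\ell^2$ norms of its coefficient vector. We first bound $\|g\|_2\|h\|_2$ in terms of $\|gh\|_1$, with a loss that does not involve $n$. The product formula then turns this into a bound on the number of terms.

### 3.1 Joining two sets in a thin direction

For a compact set $S\subset\mathbb R^n$ and $\varphi\in\mathbb R^n$, define the width
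$$w_S(\varphi)=\max_{v\in S}\langle v,\varphi\rangle-\min_{v\in S}\langle v,\varphi\rangle .$$
It is a seminorm in $\varphi$ and depends only on the convex hull of $S$. We identify subsets of $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ with periodic subsets of $\mathbb R^n$, and write $\operatorname{vol}$ for the Haar probability measure.

**Lemma 4.** *Let $\rho$ be a probability density on $\mathbb T$, and put $\tau=\frac12\int_0^1|\rho-1|$. There is a $1$-periodic function $\xi:\mathbb R\to\mathbb R$ such that*

1. *$\xi$ has mean zero and takes its values in an interval of length $\tau$;*
2. *if $\omega$ is uniform on $[0,1)$, then $\omega+\xi(\omega)$ modulo $1$ has density $\rho$.*

*Proof.* Put $F(t)=\int_0^t\rho$. The function $F(t)-t$ is periodic. Its oscillation is at most $\tau$, because $|\int_I(\rho-1)|\le\tau$ for every interval $I$ of length at most $1$.

Let $Q(u)=\min\{t:F(t)\ge u\}$. Then $F(Q(u))=u$ and $Q(u+1)=Q(u)+1$. Thus $Q(u)-u$ is also periodic with oscillation at most $\tau$. As a quantile function, $Q$ carries the uniform measure on $\mathbb T$ to the measure with density $\rho$.

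Put $c=-\int_0^1(Q(u)-u)\,du$ and
$$\xi(\omega)=Q(\omega+c)-\omega=\big[Q(\omega+c)-(\omega+c)\big]+c .$$
The last expression gives the first claim. The second holds because $\omega+c$ is uniform modulo $1$. ∎

These formulas show that $\xi$ is jointly measurable when $\rho$ depends measurably on a parameter.

**Lemma 5.** *Let $S\subset[0,d]^n$ have $s\ge2$ points. Let $A,B\subset\mathbb T^n$ be Borel sets of volumes $e^{-\alpha}$ and $e^{-\beta}$. There are $\theta,\varphi\in\mathbb R^n$ with $\theta\in A$, $\theta+\varphi\in B$ and*
$$w_S(\varphi)\le d\sqrt{2(\alpha+\beta)\log s}.$$

*Proof.* Let $\mu$ be the uniform probability measure on $A$. Let $\omega_1,\dots,\omega_n$ be independent and uniform on $[0,1)$. We define $X_i=\omega_i+\xi_i$ successively.

Given $X_1,\dots,X_{i-1}$, let $\rho_i$ be the conditional density under $\mu$ of the $i$-th coordinate, when the earlier coordinates take these values. Let $\xi_i$ be the value at $\omega_i$ of the function that Lemma 4 assigns to $\rho_i$. Then $X=\omega+\xi$ has law $\mu$ modulo $\mathbb Z^n$, so $X\in A$ almost surely.

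Put $\tau_i=\frac12\int|\rho_i-1|$. This is a function of $\omega_1,\dots,\omega_{i-1}$. The relative entropy of $\mu$ with respect to Haar measure is $\alpha$. Pinsker's inequality and the chain rule for relative entropy give
$$\mathbb E\sum_i\tau_i^2\le\frac12\sum_i\mathbb E\int\rho_i\log\rho_i=\frac\alpha2 .\tag{2}$$

Fix $t>0$ and $v\in S$. Conditionally on $\omega_1,\dots,\omega_{i-1}$, the variable $v_i\xi_i$ has mean zero and lies in an interval of length at most $d\tau_i$. By Hoeffding's lemma,
$$\mathbb E\big[e^{tv_i\xi_i}\mid\omega_1,\dots,\omega_{i-1}\big]\le e^{t^2d^2\tau_i^2/8}.$$
By successive conditioning, the variable
$$M_v=\exp\Big(t\langle v,\xi\rangle-\frac{t^2d^2}{8}\sum_i\tau_i^2\Big)$$
has expectation at most $1$. By Jensen's inequality,
$$\mathbb E\log\max_{v\in S}M_v\le\log\sum_{v\in S}\mathbb EM_v\le\log s .$$
Together with (2), this gives
$$\mathbb E\max_{v\in S}\langle v,\xi\rangle\le\frac{\log s}{t}+\frac{td^2\alpha}{16}.$$
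The infimum of the right side over $t>0$ is $\frac d2\sqrt{\alpha\log s}$. The same argument applies to $-\xi$. Hence $\mathbb E\,w_S(\xi)\le d\sqrt{\alpha\log s}$.

Repeat the construction for $B$, using the same $\omega$. We obtain $Y=\omega+\eta$, with $Y\in B$ almost surely and $\mathbb E\,w_S(\eta)\le d\sqrt{\beta\log s}$. Since $Y-X=\eta-\xi$,
$$\mathbb E\,w_S(Y-X)\le d\,(\sqrt\alpha+\sqrt\beta)\sqrt{\log s}\le d\sqrt{2(\alpha+\beta)\log s}.$$
With positive probability $w_S(Y-X)$ is at most its mean. Choose such an outcome with $X\in A$ and $Y\in B$, and set $\theta=X$ and $\varphi=Y-X$. ∎

### 3.2 A norm inequality for factors

**Proposition 6.** *Let $f=gh\in\mathbb C[x_1,\dots,x_n]$ have $s\ge2$ terms and $\operatorname{ideg}f\le d$. Put $\ell=\log(4\|g\|_0\|h\|_0)$. For every $0<\delta\le\frac12$,*
$$\log(\|g\|_2\|h\|_2)\le\log(2\|f\|_1)+2\delta\ell+8\pi^2\delta^{-3}d^2\log s .$$

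*Proof.* For a polynomial $u=\sum_mu_mx^m$, write $\tilde u(\theta)=\sum_mu_me^{2\pi i\langle m,\theta\rangle}$.

*Step 1: choosing two points.* Let
$$A=\{\theta:|\tilde g(\theta)|^2\ge\tfrac12\|g\|_2^2\},\qquad B=\{\theta:|\tilde h(\theta)|^2\ge\tfrac12\|h\|_2^2\}.$$
The mean of $|\tilde g|^2$ on $\mathbb T^n$ is $\|g\|_2^2$. Its maximum is at most $\|g\|_1^2\le\|g\|_0\|g\|_2^2$. Therefore $1\le\frac12+\|g\|_0\operatorname{vol}A$, that is, $\operatorname{vol}A\ge1/(2\|g\|_0)$. Likewise $\operatorname{vol}B\ge1/(2\|h\|_0)$.

Lemma 5, applied with $S=\operatorname{supp}f$, gives $\theta\in A$ and $\theta+\varphi\in B$ such that
$$w:=w_{P_f}(\varphi)\le d\sqrt{2\ell\log s}.\tag{3}$$

*Step 2: restricting to a complex line.* The functional $\langle\cdot,\varphi\rangle$ maps $P_g$ and $P_h$ onto intervals. Call their midpoints $a$ and $b$. Since $P_f=P_g+P_h$, the lengths of these intervals add up to $w$, and the image of $P_f$ has midpoint $a+b$.

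Define entire functions of $z\in\mathbb C$ by
$$U(z)=e^{-2\pi iaz}\,\tilde g(\theta+z\varphi),\qquad V(z)=e^{-2\pi ibz}\,\tilde h(\theta+z\varphi).$$
Their product is $e^{-2\pi i(a+b)z}\tilde f(\theta+z\varphi)$. Estimating term by term gives
$$|V(z)|\le\|h\|_1e^{\pi w|z|},\qquad|U(z)V(z)|\le\|f\|_1e^{\pi w|z|}.\tag{4}$$
By the choice of $\theta$ and $\varphi$,
$$|U(0)|\ge\|g\|_2/\sqrt2,\qquad|V(1)|\ge\|h\|_2/\sqrt2.\tag{5}$$

*Step 3: averaging over a circle.* Put $R=1+1/\delta$, and let $\operatorname{Av}$ denote the average over the circle $|z|=R$. Since $\log|U|$ is subharmonic,
$$\log|U(0)|\le\operatorname{Av}\log|U|.\tag{6}$$

Put $L=\log\|h\|_1+\pi wR$. By (4), the superharmonic function $L-\log|V|$ is nonnegative on the disc $|z|\le R$. The Poisson kernel of this disc at the point $1$, normalized to have average $1$, is at least $\frac{R-1}{R+1}=\frac1{1+2\delta}$. Hence
$$L-\operatorname{Av}\log|V|\le(1+2\delta)\big(L-\log|V(1)|\big).$$
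By (5) and the inequality $\|h\|_1\le\|h\|_0^{1/2}\|h\|_2$, we have $L-\log|V(1)|\le\ell/2+\pi wR$. Rearranging, and using $2\delta\le1$, we get
$$\log|V(1)|\le\operatorname{Av}\log|V|+2\delta\big(L-\log|V(1)|\big)\le\operatorname{Av}\log|V|+\delta\ell+\pi wR.\tag{7}$$

Add (6) and (7). Use (5) on the left and the second bound of (4) on the right. This gives
$$\log(\|g\|_2\|h\|_2)\le\log(2\|f\|_1)+\delta\ell+2\pi wR .$$
Finally $R\le2/\delta$, so (3) and the AM–GM inequality give
$$2\pi wR\le\frac{4\pi d}{\delta}\sqrt{2\ell\log s}\le\delta\ell+8\pi^2\delta^{-3}d^2\log s .\qquad∎$$

### 3.3 Proof of Theorem B

If $s=1$, then $g$ and $h$ are monomials and the claim is trivial. Assume $s\ge2$. A polynomial that is irreducible over $\overline{\mathbb Q}$ stays irreducible over $\mathbb C$. So after rescaling $g$ and $h$, we may assume that $f,g,h$ have coefficients in a number field $K$.

For each place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value on $\mathbb Q_v$, and put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. The weights $n_v$ of the archimedean places add up to $1$. The product formula says that $\sum_vn_v\log|c|_v=0$ for $c\in K^\times$. The height is defined by
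$$\log H(f)=\sum_vn_v\log\max_m|f_m|_v ,$$
and satisfies $H(f)\ge1$.

For a nonzero polynomial $u$ over $K$, put
$$N_v(u)=\begin{cases}\big(\sum_m|u_m|_v^2\big)^{1/2}&\text{if $v$ is archimedean},\\ \max_m|u_m|_v&\text{otherwise}.\end{cases}$$
Let $\gamma_v$ be the geometric mean of the numbers $|u_m|_v$ over $m\in\operatorname{supp}u$. At a finite place, $N_v(u)\ge\gamma_v$. At an archimedean place, the AM–GM inequality gives $N_v(u)\ge\|u\|_0^{1/2}\gamma_v$. The product formula gives $\sum_vn_v\log\gamma_v=0$. Hence
$$\sum_vn_v\log N_v(u)\ge\tfrac12\log\|u\|_0 .\tag{8}$$

Put $\ell=\log(4\|g\|_0\|h\|_0)$. At a finite place, Gauss's lemma gives $N_v(g)N_v(h)=\max_m|f_m|_v$. At an archimedean place, apply Proposition 6 under the corresponding embedding of $K$ into $\mathbb C$. Embeddings preserve supports, so
$$\log\big(N_v(g)N_v(h)\big)\le\log\max_m|f_m|_v+\log(2s)+2\delta\ell+8\pi^2\delta^{-3}d^2\log s .$$
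Sum over all places with the weights $n_v$. By (8), the left side of the sum is at least $\ell/2-\log2$. Therefore
$$\big(\tfrac12-2\delta\big)\ell\le\log H(f)+\log(4s)+8\pi^2\delta^{-3}d^2\log s .$$

Take $\delta=\varepsilon/12$. Then $(\frac12-2\delta)^{-1}=\frac6{3-\varepsilon}\le2+\varepsilon\le3$. Also $\log(4s)\le3\log s$. Thus
$$\ell\le(2+\varepsilon)\log H(f)+\big(9+24\pi^2\,12^3\varepsilon^{-3}d^2\big)\log s .$$
This proves Theorem B with $C=10^6$. ∎

## 4. Proof of Corollary D

We use two known deterministic algorithms. Their running times are stated up to the cost of univariate factorization. That cost is polynomial over finite fields of fixed characteristic (Berlekamp) and over $\mathbb Q$ (Lenstra–Lenstra–Lovász).

- **[CS26].** Given $f$ with at most $S$ terms and $\operatorname{ideg}f\le d$, one can find in time $\mathrm{poly}(n,d!,S^d)$ the largest monomial divisor of $f$, together with all divisors that have at most $S$ terms and are not divisible by a variable.
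- **[BKRS26, Main Theorem 2].** Given $f$ with $s$ terms and $\operatorname{ideg}f\le D$, one can find in time $\mathrm{poly}(n,s^{d^2\log n},D^{d\log s})$ a list of polynomials containing every factor that has individual degree at most $d$ and is not divisible by a variable. The list may also contain non-factors.

**(1)** Let $S$ be the bound from Theorem A, or from Theorem B with $\varepsilon=1$. It is polynomial in the input size. Run the first algorithm with this $S$. Its output then contains, up to scalars, all divisors of $f$ that are not divisible by a variable.

The irreducible ones are the nonconstant entries that are not proportional to a product of two nonconstant entries. The multiplicity of such an entry is the largest $j\le d$ for which its $j$-th power is proportional to an entry. All these checks take polynomial time.

**(2)** We may assume $f,h\ne0$. Put $\lambda=(p-1)\lceil\log_p(D+1)\rceil$. If $h\mid f$, then Theorem C gives $\|f/h\|_0\le s^\lambda$.

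Perform long division in lexicographic order. Accept if the remainder becomes zero. Reject if the leading monomial of the remainder is not divisible by that of $h$, or if the remainder is still nonzero after $s^\lambda$ steps.

Acceptance implies $h\mid f$. Conversely, if $h\mid f$, then each step produces a new term of $f/h$, so the algorithm accepts. Throughout, the remainder has at most $s+s^{\lambda+1}$ terms and individual degree at most $(s^\lambda+1)D$. Since $\lambda=O_p(\log D)$, the running time is as claimed.

**(3)** Run the second algorithm and discard the entries of individual degree greater than $d$. The list has quasi-polynomially many entries, each with quasi-polynomially many terms. Test each entry using (2), and keep the divisors. A quasi-polynomial quantity raised to the power $O(\log D)$ is still quasi-polynomial. ∎

## References

- **[BHS26]** V. Bhargava, I. Hu, A. Shaaban, *On sparsity gaps in symmetric polynomial factors*, arXiv:2612.07697.
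- **[BKRS26]** S. Bhattacharjee, R. Kothary, S. S. Rai, S. Saraf, *Deterministic algorithms for low individual degree factors of sparse polynomials*, arXiv:2606.27293.
- **[BSV20]** V. Bhargava, S. Saraf, I. Volkovich, *Deterministic factorization of sparse polynomials with bounded individual degree*, J. ACM 67 (2020); arXiv:1808.06655.
- **[BV25]** P. Bisht, I. Volkovich, *On solving sparse polynomial factorization related problems*, Comput. Complexity (2025); ECCC TR22-070.
- **[Chr79]** G. Christol, *Ensembles presque périodiques k-reconnaissables*, Theoret. Comput. Sci. 9 (1979).
- **[CS26]** A. Chuyoon, A. Shpilka, *On factorization of sparse polynomials of bounded individual degree*, CCC 2026; arXiv:2603.07589.
- **[DST24]** P. Dutta, A. Sinhababu, T. Thierauf, *Derandomizing multivariate polynomial factoring for low degree factors*, APPROX/RANDOM 2024.
- **[ER26]** *Deterministic polynomial-time exact-root computation for sparse polynomials with bounded total degree*, arXiv:2607.02364.
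- **[For15]** M. A. Forbes, *Deterministic divisibility testing via shifted partial derivatives*, FOCS 2015.
- **[GK85]** J. von zur Gathen, E. Kaltofen, *Factoring sparse multivariate polynomials*, J. Comput. System Sci. 31 (1985).
- **[Mar86]** K. Marton, *A simple proof of the blowing-up lemma*, IEEE Trans. Inform. Theory 32 (1986).
- **[SS09]** I. Soprunov, J. Soprunova, *Toric surface codes and Minkowski length of polygons*, SIAM J. Discrete Math. 23 (2009).
- **[SV10]** A. Shpilka, I. Volkovich, *On the relation between polynomial identity testing and finding variable disjoint factors*, ICALP 2010.
- **[Tal96]** M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).
- **[Vol17]** I. Volkovich, *On some computations on sparse polynomials*, APPROX/RANDOM 2017.
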